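\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Uniform independence in the actions of a torsion-free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite finitely generated torsion-free group whose minimal and ergodic actions all exhibit a polynomial amount of independence along a fixed sequence of scales. The group satisfies a discrete version of Cowling's theorem: any tensor product of $10^5$ unitary representations without invariant vectors is tempered. Moreover, it has no non-trivial bi-Lipschitz action on a doubling metric space. This yields a finitely presented torsion-free group with no non-trivial $C^1$ action on a compact manifold.
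\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$, and let $B_R$ be the ball of radius $R$ about the identity. An action of $G$ on a compact space is \emph{minimal} if all orbits are dense. A probability-preserving action is \emph{ergodic} if all invariant sets have measure $0$ or $1$. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation $\lambda$. A metric space is \emph{doubling} if, for some $N$, each ball can be covered by $N$ balls of half its radius.

\medskip

Kerr and Li \cite{KL} described entropy, sequence entropy and tameness through combinatorial independence. Call $J\subset G$ an \emph{independence set} for subsets $U_1,\dots,U_n$ of a $G$-space if $\bigcap_{g\in J}gU_{s(g)}\ne\emptyset$ for every $s\colon J\to\{1,\dots,n\}$. For the familiar groups, the amount of independence varies greatly from one action to another. We show that a group can force large independence sets in all its minimal actions.

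In Section \ref{sec:group} we construct an infinite finitely generated torsion-free group $G$, together with integers $R_1<R_2<\cdots$. The theorems below refer to this group. A set $F\subset G$ is \emph{admissible of level $i$} if
\[
F\subset B_{R_i}\quad\text{and}\quad |F|\ge e^{\sqrt{R_i}}.
\]
The ball $B_{R_i}$ will itself be admissible. Put $c=10^{-6}$.

\begin{thm}\label{thm:min}
Let $G$ act minimally on a compact Hausdorff space, and let $U_1,\dots,U_n$ be non-empty open sets. For all large $i$, every admissible set $F$ of level $i$ contains an independence set for $U_1,\dots,U_n$ with at least $|F|^c$ elements.
\end{thm}

Estimates valid for all ergodic actions are well known for Lie groups. Cowling \cite{Co} proved that for a connected simple Lie group with finite centre and real rank at least two, one fixed tensor power of every unitary representation without invariant vectors is tempered. Nevo \cite{Ne} deduced uniform bounds for averaging operators, and Bj\"orklund, Einsiedler and Gorodnik \cite{BEG} obtained quantitative multiple mixing. For the qualitative theory on other locally compact groups, see \cite{CCLTV,CT}.

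Cowling's theorem does not pass to lattices. If $H$ is a non-amenable subgroup of infinite index in a discrete group, then no tensor power of the quasi-regular representation associated with $H$ is tempered. This leads to the following question.

\begin{ques}\label{q:cowling}
Is there a non-amenable discrete group for which one fixed tensor power of every unitary representation without invariant vectors is tempered?
\end{ques}

The answer is yes.

\begin{thm}\label{thm:temp}
Let $n=10^5$, and let $\pi_1,\dots,\pi_n$ be unitary representations of $G$ without non-zero invariant vectors. Then $\pi_1\otimes\dots\otimes\pi_n$ is tempered. Moreover, $\|\pi_1(\mu)\|\le\|\lambda(\mu)\|^{1/n}$ for every probability measure $\mu$ on $G$.
\end{thm}

There is also a version of high order, with a bound that does not depend on the action.

\begin{thm}\label{thm:erg}
The following holds for all large $i$ and all admissible $F$ of level $i$. If $G$ acts ergodically on a probability space $(\Omega,m)$, if $\alpha$ is a partition with at most $|F|^c$ atoms, and if $n\le|F|^c$, then
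\[
\frac1{|F|^n}\sum_{b_1,\dots,b_n\in F}\ \sum_{A_1,\dots,A_n\in\alpha}
\Bigl|m\Bigl(\bigcap_{j=1}^n b_jA_j\Bigr)-\prod_{j=1}^n m(A_j)\Bigr|\le|F|^{-c}.
\]
\end{thm}

So much independence cannot be realized by Lipschitz maps in finite dimension, which connects our construction with the Zimmer program. Brown, Fisher and Hurtado \cite{BFH} showed that smooth actions of cocompact higher rank lattices on compact manifolds of small dimension have finite image. Fisher and Silberman \cite{FS} constructed finitely presented torsion-free groups with no non-trivial smooth \emph{volume-preserving} action on any compact manifold. Without an invariant volume, the examples known to us rely on torsion. Their work thus leaves the next question.

\begin{ques}\label{q:zimmer}
Is there a non-trivial finitely presented torsion-free group all of whose actions by diffeomorphisms on compact manifolds are trivial?
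\end{ques}

We answer it in a stronger form.

\begin{thm}\label{thm:lip}
Every action of $G$ by bi-Lipschitz homeomorphisms on a doubling metric space is trivial. There is an infinite finitely presented torsion-free group with the same property. In particular, neither group has a non-trivial $C^1$ action on a compact manifold.
\end{thm}

The construction descends from Gromov's random labellings of graphs \cite{Gr}, as developed by Silberman \cite{Si} and by Arzhantseva and Delzant \cite{AD}. The closest earlier work is that of Gerasimova, Gruber, Monod and Thom \cite{GGMT}, who treat the finite subsets of a group in turn by adding random graphs of large degree, in order to control Cheeger constants. Related predecessors are the uniform Kazhdan groups of Osin and Sonkin \cite{OS} and Ollivier's study of spectral radii of random quotients \cite{Ol1}. We add hypergraphs that look random to every colouring with exponentially many colours, and we do so by Dehn fillings that almost preserve prescribed operator norms.

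The constants are far from optimal. We do not know whether some non-amenable group satisfies Theorem \ref{thm:temp} with $n=1$, and we prove nothing about actions on manifolds by general homeomorphisms.

Section \ref{sec:pre} fixes notation and introduces the main notion. Section \ref{sec:group} constructs $G$. Sections \ref{sec:min}, \ref{sec:erg} and \ref{sec:lip} contain the proofs of the four theorems. The inductive step of the construction is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

Unless otherwise stated, probability measures on discrete sets are finitely supported. The uniform measure on a finite set $F$ is $u_F$. For a probability measure $\mu$ on a group $G$, we write $\mu^k$ for the product measure on $G^k$, $\mu^{*k}$ for the convolution power, and $\|\mu\|$ for the operator norm of $\lambda(\mu)$. If $Z$ is a $G$-set, $\|\mu\|_Z$ is the norm of $\mu$ acting on $\ell^2(Z)$. The symbols $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the $\ell^1$ and $\ell^2$ norms.

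\begin{defn}\label{def:dec}
A probability measure $\mu$ on $G$ is \emph{$k$-decoupled} if there are a probability measure $\sigma$ on $G\times(\supp\mu)^k$ and probability measures $\beta_1,\dots,\beta_k$ on $G$, all with rational values, such that the following holds. If $(x,\ba)$ has law $\sigma$, then for every colouring $\chi$ of $G$ with at most $2^k$ colours,
\begin{equation}\label{eq:dec}
\bigl\|\operatorname{law}\bigl(\ba,\chi(xa_1),\dots,\chi(xa_k)\bigr)-\mu^k\times\chi_*\beta_1\times\dots\times\chi_*\beta_k\bigr\|_1\le\frac1k .
\end{equation}
\end{defn}

We call the two measures in \eqref{eq:dec} the \emph{true law} and the \emph{product law}. An event that is impossible under the true law has probability at most $1/k$ under the product law. Since colourings can be pulled back, the image of a $k$-decoupled measure in a quotient group is $k$-decoupled.

We use the standard theory of hyperbolic groups \cite{BH,CDP}, including stability of quasi-geodesics and the local-to-global principle for them. In a torsion-free hyperbolic group, centralizers of non-trivial elements are cyclic and square roots are unique. Every hyperbolic group has rapid decay \cite{dlH}. In particular, there is a polynomial $P$ such that
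\begin{equation}\label{eq:rd}
\|u_F\|\le P(R)\,|F|^{-1/2}\qquad\text{for all non-empty }F\subset B_R .
\end{equation}

We also need the following form of the Sauer--Shelah lemma.

\begin{lem}[Karpovsky--Milman \cite{KM}]\label{lem:km}
Let $|T|=q$ and $A\subset T^k$. If $|A|>\sum_{j<l}\binom kj(q-1)^{k-j}$, then $A$ projects onto $T^J$ for some $J\subset\{1,\dots,k\}$ with $|J|=l$.
\end{lem}

\section{Construction of the group}\label{sec:group}

The construction rests on the next lemma. Its proof is independent of the applications and is given in Appendix \ref{app}. A bar denotes the image in a quotient.

\begin{lem}\label{lem:step}
Let $G$ be a torsion-free hyperbolic group, let $k\ge10^4$, and let $\mu$ be a probability measure on $G$ with $\|\mu\|\le k^{-12000}$. Let $W\subset G$ be finite, let $\mathcal F$ be a finite set of probability measures on $G$, and let $\eta>0$. Then $G$ has a torsion-free hyperbolic quotient $\bar G$ such that
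\begin{enumerate}
\item the quotient map is injective on $W$;
\item $\|\bar f\|\le\|f\|+2\eta$ for all $f\in\mathcal F$;
\item $\bar\mu$ is $k$-decoupled.
\end{enumerate}
\end{lem}

For a finite set $F$, put $k(F)=\lfloor|F|^{1/36000}\rfloor$.

\begin{prop}\label{prop:group}
There are an infinite, finitely generated, recursively presented, torsion-free group $G$ with property \textup{(T)} and integers $R_1<R_2<\cdots$ such that for every $i$:
\begin{enumerate}
\item $R_i\ge(|S|+1)^i$, and $B_{R_i}$ is admissible of level $i$;
\item for each admissible $F$ of level $i$, both $u_F$ and $u_F*u_{B_i}$ are $k(F)$-decoupled.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G_0$ be an infinite torsion-free hyperbolic group with property (T), such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. Fix a finite symmetric generating set $S$ and use it in all quotients. Put $R_0=1$.

Suppose that an infinite torsion-free hyperbolic quotient $G_{i-1}$ has been chosen. It is non-amenable, so it has exponential growth. By \eqref{eq:rd}, we can choose $R_i>R_{i-1}$ such that (1) holds in $G_{i-1}$, and such that every admissible $F\subset G_{i-1}$ of level $i$ satisfies
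\[
k(F)\ge10^4,\qquad \|u_F\|\le\tfrac12|F|^{-1/3}.
\]
Apply Lemma \ref{lem:step} successively to the finitely many measures in (2). At each step keep the quotient map injective on $B_{2R_i}$, and choose $\eta$ so small that all the inequalities $\|u_F\|<|F|^{-1/3}$ persist. The lemma remains applicable because
\[
\|u_F*u_{B_i}\|\le\|u_F\|<|F|^{-1/3}\le k(F)^{-12000}.
\]
We obtain a torsion-free hyperbolic quotient $G_i$ satisfying (1) and (2) at level $i$. It is non-trivial, hence infinite.

Let $G$ be the direct limit. It is torsion-free and has property (T). The map $G_i\to G$ is injective on $B_{2R_i}$, so $G$ is infinite and satisfies (1) and (2).

It remains to make the choices effective. To continue the induction, we only need a torsion-free hyperbolic quotient $G_i$ of $G_{i-1}$, injective on $B_{2R_{i-1}}$, and an integer $R_i>R_{i-1}$ satisfying (1) and (2) in $G_i$. There is a procedure that halts exactly on finite presentations of hyperbolic groups and returns a hyperbolicity constant \cite{Pa}. With this constant one can solve the word problem. One can also test for torsion, since every finite subgroup is conjugate into a ball of computable radius. Given the rational measures in Definition \ref{def:dec}, checking \eqref{eq:dec} is a finite computation. Exhaustive search therefore finds suitable $G_i$ and $R_i$, and the resulting $G$ is recursively presented.
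\end{proof}

In Sections \ref{sec:min}--\ref{sec:lip}, $G$ is this group, $F$ is admissible of level $i$, $k=k(F)$ and $T=B_i$. For all large $i$,
\begin{equation}\label{eq:sizes}
k\ge|F|^{27c},\qquad |T|\le R_i\le|F|^{c}.
\end{equation}
When $\mu=u_F*u_T$, we write $a_j=b_jt_j$, where $(\bb,\bt)$ is drawn from $u_F^k\times u_T^k$ conditioned on these products. Adding $(\bb,\bt)$ in this way to both laws in \eqref{eq:dec} does not change their distance. Under the product law, $\bb$, $\bt$ and the colours are independent.

\section{Proof of Theorem \ref{thm:min}}\label{sec:min}

Let $X$ be the space acted upon. By minimality and compactness, there is a finite set $T_0\subset G$ with $X=\bigcup_{t\in T_0}t^{-1}U_l$ for each $l$. Fix $y\in X$. Colour $g\in G$ by a tuple $\chi(g)=(\tau_1,\dots,\tau_n)\in T_0^n$ such that $\tau_lg^{-1}y\in U_l$ for all $l$. For large $i$, we have $T_0\subset T$ and there are at most $2^k$ colours.

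Apply \eqref{eq:dec} to $u_F*u_T$. Call a triple $(\bb,\bt,\boldsymbol\gamma)$ \emph{realized} if some $x\in G$ satisfies $\chi(xb_jt_j)=\gamma_j$ for all $j\le k$. Under the product law, the triple is realized with probability at least $1-1/k$, and the entries of $\bb$ are distinct with probability at least $1-k^2/|F|$. Hence there are $\boldsymbol\gamma$ and $\bb$, the latter with distinct entries, such that
\[
A=\{\bt\in T^k:(\bb,\bt,\boldsymbol\gamma)\text{ is realized}\}
\]
has at least $q^k/2$ elements, where $q=|T|$. Chebyshev's inequality for the binomial distribution gives
\[
q^{-k}\sum_{j<k/(2q)}\binom kj(q-1)^{k-j}\le\frac{4q}k<\frac12 .
\]
By Lemma \ref{lem:km} and \eqref{eq:sizes}, $A$ projects onto $T^J$ for some $J$ with $|J|\ge k/(2q)\ge|F|^c$.

Given $s\colon J\to\{1,\dots,n\}$, choose $\bt\in A$ such that $t_j$ is the $s(j)$-th entry of $\gamma_j$ for each $j\in J$. If $x$ realizes this triple, then
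\[
b_j^{-1}x^{-1}y=t_j(xb_jt_j)^{-1}y\in U_{s(j)}\qquad(j\in J).
\]
Thus $x^{-1}y\in\bigcap_{j\in J}b_jU_{s(j)}$, and $\{b_j:j\in J\}$ is the required independence set. \qed

\section{Proofs of Theorems \ref{thm:temp} and \ref{thm:erg}}\label{sec:erg}

We first estimate averages over admissible sets in unitary representations, and then use this estimate for ergodic actions.

\subsection{Unitary representations}

\begin{lem}\label{lem:gap}
For all large $i$, all admissible $F$ of level $i$, and all unitary representations $\pi$ without non-zero invariant vectors, $\|\pi(u_F)\|\le|F|^{-10c}$.
\end{lem}

\begin{proof}
Let $\xi$ be a unit vector and $\psi(g)=\re\langle\pi(g)\xi,\xi\rangle$. Colour $G$ by the signs of a centred real Gaussian process with covariance $\psi(g^{-1}h)$. Then $\E\chi(g)\chi(h)=A(g^{-1}h)$, where $\psi=\Theta\circ A$ and $\Theta(s)=\sin(s\arcsin1)$. The function $\Theta$ is $2$-Lipschitz.

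Apply \eqref{eq:dec} to $\mu=u_F*u_T$, test it against $\Phi(a_1,a_2)$ times the product of the first two colours, where $|\Phi|\le1$, and average over the colouring. The law of $\ba$ under $\sigma$ is within $1/k$ of $\mu^k$. So there is a number $\kappa$, independent of $\Phi$, such that
\[
\Bigl|\int\Phi(a_1,a_2)\bigl(A(a_1^{-1}a_2)-\kappa\bigr)\,d\mu^2\Bigr|\le\frac2k .
\]
Hence $\int|\psi(a_1^{-1}a_2)-\Theta(\kappa)|\,d\mu^2\le4/k$. Conditioning on $t_1$ and $t_2$ gives, for all $t,t'\in T$,
\[
\bigl|\re\langle\pi(u_F)\pi(t)\xi,\pi(u_F)\pi(t')\xi\rangle-\Theta(\kappa)\bigr|\le4|T|^2/k .
\]
Expanding the square, we get $\|\pi(u_F)(\pi(t)-1)\xi\|\le4|T|k^{-1/2}$. This holds for every unit vector $\xi$. Taking adjoints, we have $\|(\pi(s)-1)\pi(u_F)^*\|\le4|T|k^{-1/2}$ for all $s\in S$. If $\kappa_0>0$ is a Kazhdan constant for $S$, it follows that $\|\pi(u_F)\|\le4\kappa_0^{-1}|T|k^{-1/2}$. Now use \eqref{eq:sizes}.
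\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:temp}]
Note that $10c=1/n$. Let $\phi(g)=\langle\pi(g)\xi,\xi\rangle$, where $\xi$ is a unit vector and $\pi$ has no non-zero invariant vector. If one of the functions $\pm\re\phi$, $\pm\operatorname{Im}\phi$ is at least $\tau>0$ on a set $F\subset B_{R_i}$, then $\|\pi(u_F)\|\ge\tau$. For large $i$, Lemma \ref{lem:gap} therefore gives
\[
\#\{g\in B_{R_i}:|\phi(g)|\ge2\tau\}\le4\max\bigl(e^{\sqrt{R_i}},\tau^{-n}\bigr).
\]
Summing over dyadic values of $\tau$, we obtain $\sum_{g\in B_{R_i}}|\phi(g)|^{2n}\le Ce^{\sqrt{R_i}}$ with an absolute constant $C$.

Let $\psi$ be the positive definite function of an elementary unit tensor in $\pi_1\otimes\dots\otimes\pi_n$. By H\"older's inequality, $\sum_{g\in B_{R_i}}|\psi(g)|^2\le Ce^{\sqrt{R_i}}$. We conclude by the argument of Cowling, Haagerup and Howe \cite{CHH}. Let $f\in\mathbb C[G]$ be supported in $B_\ell$, and put $h=f^**f$ and $j=\lfloor R_i/(2\ell)\rfloor$. Jensen's inequality and the Cauchy--Schwarz inequality give
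\[
|\psi(f)|^{2j}\le\psi(h)^j\le\psi(h^{*j})\le\|h^{*j}\|_2\bigl(Ce^{\sqrt{R_i}}\bigr)^{1/2}\le\|\lambda(f)\|^{2j}\bigl(Ce^{\sqrt{R_i}}\bigr)^{1/2}.
\]
Letting $i\to\infty$, we get $|\psi(f)|\le\|\lambda(f)\|$. Thus each elementary tensor generates a tempered subrepresentation. These tensors span a dense subspace, which proves the first assertion.

Finally, for any probability measure $\mu$ and any unit vectors $\xi,\xi'$,
\[
|\langle\pi_1(\mu)\xi,\xi'\rangle|^n\le\sum_g\mu(g)|\langle\pi_1(g)\xi,\xi'\rangle|^n\le\|\lambda(\mu)\|,
\]
because $(\pi_1\otimes\overline{\pi_1})^{\otimes n/2}$ is tempered. This last step is Nevo's spectral transfer \cite{Ne}.
\end{proof}

\subsection{Ergodic actions}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
For $\bb\in F^n$, let $P_\bb$ be the probability measure on $\alpha^n$ given by $P_\bb(A_1,\dots,A_n)=m(\bigcap_jb_jA_j)$. For $\omega\in\Omega$, colour $g$ by the atom containing $g^{-1}\omega$. Apply \eqref{eq:dec} to $u_F$, keep the first $n$ coordinates, and integrate over $\omega$. Since $m$ is invariant, the translation by $x$ disappears. We obtain a probability measure $Q$ on $\alpha^n$ with $\E\|P_\bb-Q\|_1\le2/k$, where $\bb$ is uniform in $F^n$. Hence
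\[
\E\|P_\bb-\bar P\|_1\le4/k,\qquad\text{where }\bar P=\E P_\bb .
\]

Define probability measures on $\alpha$ by $p(A)=m(A)$ and $p_\omega(A)=|F|^{-1}\sum_{b\in F}1_{bA}(\omega)$. Then $\bar P=\int p_\omega^n\,dm(\omega)$. By ergodicity, Lemma \ref{lem:gap} applies to the functions of mean zero in $L^2(m)$. Therefore
\[
\|\bar P-p^n\|_1\le n\int\|p_\omega-p\|_1\,dm\le n|F|^{-10c}\sum_{A\in\alpha}\sqrt{m(A)}\le|F|^{-8c}.
\]
By \eqref{eq:sizes}, $4/k+|F|^{-8c}\le|F|^{-c}$ for large $i$.
\end{proof}

\section{Lipschitz actions on doubling spaces}\label{sec:lip}

Here we use the large number of colours allowed in \eqref{eq:dec}. A colour will record a position accurately enough to predict its image under any element of $B_{4R_i}$.

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $G$ act on a doubling space $(X,d)$, with every $s\in S$ acting as an $L$-Lipschitz map, $L\ge1$. Put $\delta(y)=\max_{s\in S}d(y,sy)$, and suppose that $\delta(y_0)>0$ for some $y_0$. For $s\in S$,
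\[
\delta(sy)\le\delta(y)+(L+1)d(y,sy)\le(L+2)\delta(y).
\]
Take $i$ large and $F=B_{R_i}$, and set $Q=(L+2)^{4R_i}$. Every $g\in B_{4R_i}$ is $Q$-Lipschitz and satisfies
\begin{equation}\label{eq:disp}
Q^{-1}\delta(y)\le\delta(gy)\le Q\delta(y),\qquad d(y,gy)\le Q\delta(y).
\end{equation}

We use the data of Definition \ref{def:dec} for $u_F*u_T$. For $j=1,2$, put $y_j=(xa_j)^{-1}y_0$, and let $\gamma_j$ be the image of $\beta_j$ under $g\mapsto g^{-1}y_0$. Partitions of $X$ define colourings of $G$ through the same map. Since $y_2=a_2^{-1}a_1y_1$ and $a_2^{-1}a_1\in B_{4R_i}$, \eqref{eq:dec} implies that for $A,B\subset X$,
\begin{equation}\label{eq:expand}
\gamma_1(A)\gamma_2(B)\le1/k\quad\text{if }gA\cap B=\emptyset\text{ for all }g\in B_{4R_i}.
\end{equation}

\emph{Step 1: concentration at one scale.} Let $d_0>0$ be a median of $\delta$ for $\gamma_1$. By \eqref{eq:disp} and \eqref{eq:expand}, the set $\{Q^{-1}d_0\le\delta\le Qd_0\}$ has $\gamma_2$-measure at least $1-4/k\ge1/2$. A second application shows that
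\[
X_0=\{Q^{-2}d_0\le\delta\le Q^2d_0\}
\]
has $\gamma_1$-measure at least $1/2$. Elements of $B_{4R_i}$ move points of $X_0$ by at most $\Delta=Q^3d_0$.

\emph{Step 2: concentration in one ball.} Use a maximal $\Delta$-separated subset of $X_0$ to partition $X_0$ into cells, each within distance $\Delta$ of its point of the subset. By doubling, the cells can be divided into $N$ families so that distinct cells in one family are at distance greater than $2\Delta$. Here $N$ depends only on $X$. One family has total $\gamma_1$-measure at least $1/(2N)$.

Some cell $A$ of this family has $\gamma_1(A)\ge1/(6N)$. Otherwise the family splits into two unions of cells, each of measure at least $1/(6N)$. Their closed $\Delta$-neighbourhoods are disjoint, so the complement of one of these neighbourhoods has $\gamma_2$-measure at least $1/2$. This contradicts \eqref{eq:expand} when $k>12N$.

Let $B$ be the closed $\Delta$-neighbourhood of $A$. It has diameter at most $4\Delta$, and \eqref{eq:expand} gives $\gamma_2(B)\ge1/2$.

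\emph{Step 3: a fine colouring.} Partition $A$ and $B\setminus A$ into pieces of diameter at most $\tau=Q^{-5}d_0$, and add the piece $X\setminus B$. By doubling, $e^{O(R_i)}$ pieces suffice. This is less than $2^k$ for large $i$, since $k\ge e^{27c\sqrt{R_i}}$. Choose a point $z_C$ in each piece $C$. If $y_1\in C\subset A$ and $y_2\in C'\subset B$, then
\begin{equation}\label{eq:close}
d(a_2^{-1}a_1z_C,z_{C'})\le2Q\tau .
\end{equation}
Under the product law, conditioned on $C\subset A$ and $C'\subset B$, the probability that \eqref{eq:close} fails is thus at most $12N/k<1/|T|$.

Now $a_2=b_2t_2$, where $t_2$ is uniform on $T$ and independent of $a_1,b_2,C,C'$. So we can fix these four variables in such a way that \eqref{eq:close} holds for every $t_2\in T$. Put $z=b_2^{-1}a_1z_C$. As $S\cup\{1\}\subset T$, we get $\delta(z)\le4Q\tau=4Q^{-4}d_0$. On the other hand, $z_C\in X_0$, so \eqref{eq:disp} gives $\delta(z)\ge Q^{-3}d_0$. Since $Q>4$, this is a contradiction. Hence the action is trivial.

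\emph{Step 4: finite presentation.} By the torsion-preserving form of Higman's embedding theorem \cite{Ch}, the recursively presented torsion-free group $G$ embeds in a finitely presented torsion-free group $P$. Fix $1\ne w\in G$. The construction in \cite[Lemma 3.6]{Mi} embeds $P$ in a finitely presented group $P_w$ that is normally generated by $w$. This group is an amalgamated product of $P*F_2$ and $F_2$, where $F_2$ is free of rank two, so it is torsion-free. In a bi-Lipschitz action of $P_w$ on a doubling space, $w$ acts trivially, and therefore so does $P_w$.

Finally, compact Riemannian manifolds are doubling, and their $C^1$ diffeomorphisms are bi-Lipschitz.
\end{proof}

The theorem fails with H\"older maps in place of Lipschitz maps. Enumerate $G$ in order of word length, and give $\{0,1\}^G$ the metric $2^{-j}$, where $j$ is the first index of disagreement. This space is doubling, and the shifts are H\"older.

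\appendix
\section{Proof of Lemma \ref{lem:step}}\label{app}

Let $G,k,\mu,W,\mathcal F,\eta$ be as in Lemma \ref{lem:step}. We may assume that $\mu\in\mathcal F$ and $\eta<1/2$. Put
\[
D=k^{420},\qquad\rho=\|\mu\|\le D^{-27}.
\]
We build two random graphs. The first gives a malnormal family of free subgroups of $G$. The second lies over the first and gives the relations to be imposed.

\subsection{Random lifts}

A \emph{$k$-graph} $B$ is a finite bipartite graph with a set $E(B)$ of \emph{centres} and a set $V(B)$ of \emph{sites}. Each site has a type in $\{1,\dots,k\}$, and each centre $e$ has exactly one neighbour $e(j)$ of each type $j$.

A \emph{labelling} assigns $\ba_e\in(\supp\mu)^k$ to each centre. The edge from $e$ to $e(j)$ carries the $j$-th entry of $\ba_e$, and the reverse edge carries its inverse. The product of the labels along a path $p$ is $w(p)\in G$. For a colouring $\chi$ of the sites by a fixed set of $2^k$ colours, let $P_{B,\chi}$ be the law of $(\ba_e,\chi(e(1)),\dots,\chi(e(k)))$ for a uniformly chosen centre $e$. Deleting a proportion $\epsilon$ of the centres changes $P_{B,\chi}$ by at most $2\epsilon$ in $\ell^1$.

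Fix $B$, a rational number $0<\theta\le1$, and probability measures $\nu_e$ on $(\supp\mu)^k$ for $e\in E(B)$. When $t=\theta n$ is an integer, the \emph{random lift} $\tilde B$ has sites $(v,s)$, $1\le s\le n$, and centres $(e,l)$, $1\le l\le t$. The centre $(e,l)$ is joined to $(e(j),\iota_{e,j}(l))$, where the $\iota_{e,j}$ are uniformly random injections, and it receives a label with law $\nu_e$. All choices are independent. The projection $\tilde B\to B$ is locally injective. For a colouring $\chi$ of the sites of $\tilde B$, let $\chi_v$ be the distribution of colours on the fibre over $v$.

\begin{lem}\label{lem:lift}
The following statements hold as $n\to\infty$.
\begin{enumerate}
\item Let $K$ be a simple graph with a map to $B$. Suppose it has $p$ vertices, of which $b$ lie over centres, and $q=O(\log n)$ edges. Then the expected number of injective lifts $K\to\tilde B$ is at most $2n^{p-q}\theta^b$.
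\item If $\theta|E(B)|\ge k^5|V(B)|$, then with probability tending to $1$, every $\chi$ satisfies
\[
\Bigl\|P_{\tilde B,\chi}-\frac1{|E(B)|}\sum_{e\in E(B)}\nu_e\times\chi_{e(1)}\times\dots\times\chi_{e(k)}\Bigr\|_1\le\frac1{10k}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) There are at most $n^p\theta^b$ choices for the vertices. Each choice prescribes $q$ values of the injections, and so has probability at most $(n-q)^{-q}\le2n^{-q}$.

(2) Fix $\chi$ and a $\{\pm1\}$-valued function $\Phi$ of a label and $k$ colours. Let $Y$ be the sum of $\Phi$ over the $N=t|E(B)|$ centres of $\tilde B$. Then $\E Y/N$ is the integral of $\Phi$ against the second measure in the statement.

Reveal the labels and the values of the injections one at a time, in $(k+1)N$ steps. Given two possible outcomes of one step, the remaining choices can be coupled, using a transposition, so that at most two summands differ. Thus the martingale differences are bounded by $4$. Azuma's inequality gives
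\[
\mathbb P\Bigl(|Y-\E Y|>\frac N{10k}\Bigr)\le2\exp\Bigl(-\frac{N}{3200k^2(k+1)}\Bigr)\le2e^{-3kn|V(B)|}.
\]
There are $2^{kn|V(B)|}$ colourings, and the number of functions $\Phi$ does not depend on $n$. A union bound completes the proof.
\end{proof}

\subsection{A malnormal family}

A family $\{H_j\}$ of subgroups is \emph{malnormal} if $H_i\cap gH_jg^{-1}\ne\{1\}$ implies $i=j$ and $g\in H_i$.

\begin{lem}\label{lem:mal}
There is a labelled $k$-graph $\Gamma$ of maximal degree at most $D$, with $n$ sites of each type and at least $Dn/2$ centres, having the following properties.
\begin{enumerate}
\item For every $\chi$, we have $\|P_{\Gamma,\chi}-\mu^k\times\chi_1\times\dots\times\chi_k\|_1\le1/(5k)$, where $\chi_j$ is the distribution of colours on the sites of type $j$.
\item The map $w$ is injective on the fundamental group of each component, and the non-trivial images $H_j$ form a malnormal family of quasi-convex subgroups.
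\item $\|f\|_{G/H_j}\le\|f\|+\eta$ for all $j$ and all $f\in\mathcal F$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the $k$-graph having $k$ sites and $D$ centres. Take its random lift with $\theta=1$, $\nu_e=\mu^k$ and $n=D^{3m}$, where $m$ is large. By Lemma \ref{lem:lift}, with probability tending to $1$, the estimate in (1) holds with $1/(10k)$ and only $o(n)$ centres lie on cycles of length at most $2m$. Delete these centres to obtain $\Gamma_0$, and condition on the unlabelled graph. The edge labels remain independent. So for a reduced path $p$ in $\Gamma_0$ with $|p|\le m$,
\begin{equation}\label{eq:law}
\|\operatorname{law}(w(p))\|_2\le\rho^{|p|}.
\end{equation}
Also, $w(p)$ lies in a given coset of a cyclic subgroup with probability at most $\rho^{|p|}$, since quasi-regular representations associated with amenable subgroups are tempered.

In Steps 1 and 2 we declare certain vertices \emph{bad}. We delete all bad centres and all centres adjacent to bad sites, and call the result $\Gamma$. The parameters $\ell_0$ and $\ell_1$ below are chosen, independently of $m$, so that each vertex is bad with probability at most $1/(200kD)$. There are at most $2Dn$ vertices. Hence, with probability at least $1/2$, at most $Dn/(50k)$ centres are deleted, and (1) follows.

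\emph{Step 1: quasi-geodesics.} Choose $\kappa>0$ such that $|B_{\kappa\ell}|\le2^\ell$ for all $\ell\ge1$. Call $v$ bad if some reduced path $p$ from $v$ satisfies $\ell_0\le|p|\le m$ and $w(p)\in B_{\kappa|p|}$. By \eqref{eq:law}, this has probability at most $\sum_{\ell\ge\ell_0}(2D\rho)^\ell$, which is small for large $\ell_0$.

After the deletions, every reduced path traces an $m$-local quasi-geodesic in $G$, with constants independent of $m$. For large $m$, the local-to-global principle shows that it traces a $K$-quasi-geodesic, with $K$ independent of $m$. This gives the injectivity and quasi-convexity in (2).

\emph{Step 2: norms.} For $f\in\mathcal F$ and small $\tau>0$, put
\[
\phi=(1-\tau)f^**f+\tau u_{B_1},\qquad z=\|\phi\|+\tau,\qquad
\mathcal G=\sum_{l\ge0}z^{-l}\phi^{*l}\in\ell^2(G).
\]
We claim that we can arrange $\|\phi\|_{G/H_j}\le z$. This is trivial if $z\ge1$, so suppose $z<1$.

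Ancona's inequality \cite[Theorem 27.12]{Wo} states that $\mathcal G(gh)\le C\mathcal G(g)\mathcal G(h)$ whenever $g$ is within a fixed distance of a geodesic from $1$ to $gh$. By Step 1, there is therefore a constant $C$, independent of $m$, such that
\[
\mathcal G(w(pq))\le C\,\mathcal G(w(p))\,\mathcal G(w(q))
\]
for all reduced paths $pq$ in $\Gamma$. Call $v$ bad if, for some $f\in\mathcal F$, the sum of $\mathcal G(w(p))$ over the reduced paths in $\Gamma_0$ of length $\ell_1$ starting at $v$ exceeds $1/(2C)$. For each $f$, this has probability at most $2C\|\mathcal G\|_2(D\rho)^{\ell_1}$ by \eqref{eq:law} and Markov's inequality. This is small for large $\ell_1$.

Cutting paths into segments of length $\ell_1$ now shows that $\mathcal G(w(p))$ is summable over all reduced paths in $\Gamma$. Hence $\sum_lz^{-l}\phi^{*l}(H_j)<\infty$. The norm of a symmetric irreducible Markov operator is the exponential rate of its return probabilities, so the claim follows. Consequently
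\[
(1-\tau)\|f\|_{G/H_j}^2\le\|\phi\|_{G/H_j}\le\|f\|^2+2\tau,
\]
which gives (3) if $\tau$ is small enough.

\emph{Step 3: coincidences.} Fix $a,b\in G$ and reduced paths $q,q'$ in $\Gamma_0$ with $|q|=m\ge|q'|$. Say that a \emph{coincidence} occurs if
\begin{equation}\label{eq:coin}
w(q)=a\,w(q')\,b,
\end{equation}
but there is no common vertex $v$ such that the initial segments $q_v,q'_v$ ending at $v$ satisfy $w(q_v)=a\,w(q'_v)$. We show that this has probability at most $\rho^{m/3}$.

Since the girth exceeds $2m$, the intersection of $q$ and $q'$ is empty or is a single subpath. In the first case, \eqref{eq:law} applies directly. In the second, write $q=q_1q_2q_3$ and $q'=q_1'q_2^{\pm1}q_3'$, where $q_2$ is the intersection. Choose a longest one of $q_1,q_2,q_3$, and condition on all labels outside it. If it is $q_1$ or $q_3$, then \eqref{eq:coin} determines its label.

Otherwise put $y=w(q_2)$ and $g=w(q_1)^{-1}a\,w(q_1')$. If the directions agree, \eqref{eq:coin} prescribes $y^{-1}gy$, and a coincidence requires $g\ne1$. So $y$ lies in a fixed coset of a cyclic subgroup. If the directions are opposite, \eqref{eq:coin} has the form $yhy=g$ with $h$ fixed. Then $(yh)^2=gh$, which determines $y$. The bound follows in all cases.

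There are at most $4D^{8m+4}$ pairs $(q,q')$, and $\rho^{m/3}\le D^{-9m}$. So for any fixed $R$, with probability tending to $1$, there is no coincidence with $a,b\in B_R$.

\emph{Step 4: malnormality.} Suppose that $1\ne h\in H_i\cap gH_jg^{-1}$. There are infinite reduced paths $p,p'$ from the respective base vertices whose initial segments trace rays $w(p_s)$ and $g\,w(p'_s)$ converging to the attracting fixed point of $h$.

Both rays are $K$-quasi-geodesic. After discarding initial segments, they start at points $y,y'$ a bounded distance apart and stay within a bounded distance of one geodesic ray from $y$. All these bounds are independent of $m$. Compare the next $m$ steps of the two rays, and take the segment whose endpoint is closer to $y$. The other segment passes within a bounded distance of that endpoint.

After possibly exchanging the rays, we obtain \eqref{eq:coin} with $a=y^{-1}y'$ and $a,b\in B_R$, where $R$ is independent of $m$. By Step 3, we may assume that it is not a coincidence. Thus $w(p_s)=g\,w(p'_t)$ for some initial segments $p_s,p'_t$ ending at the same vertex of $\Gamma$. It follows that $i=j$ and $g=w(p_s(p'_t)^{-1})\in H_i$.

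All the required events hold simultaneously with probability at least $1/2-o(1)$.
\end{proof}

\subsection{Norms under Dehn filling}

\begin{lem}\label{lem:fill}
Let $\{H_j\}$ be a non-empty finite malnormal family of non-trivial proper quasi-convex subgroups of $G$, and put $Z=\bigsqcup_jG/H_j$. There is a finite set $W_0\subset G\setminus\{1\}$ with the following property. Suppose that the subgroups $N_j\lhd H_j$ avoid $W_0$ and that each $H_j/N_j$ is torsion-free and hyperbolic. Then $\bar G=G/\langle\!\langle\bigcup_jN_j\rangle\!\rangle$ is torsion-free and hyperbolic, the quotient map is injective on $W$, and $\|\bar f\|\le\|f\|_Z+\eta$ for all $f\in\mathcal F$.
\end{lem}

\begin{proof}
By \cite[Theorem 7.11]{Bo}, $G$ is hyperbolic relative to $\{H_j\}$. Let $X$ be the cusped space of Groves and Manning \cite{GM}. It is a locally finite hyperbolic graph, obtained from a Cayley graph by attaching a horoball to each coset in $Z$.

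We use the Dehn filling theorem \cite{GM,Os2} in the form of \cite[Theorem 2.1 and Proposition 2.3]{AGM}. It provides a constant $\delta$ such that, for any given finite subset of $G$, the following holds when $W_0$ is large enough. The quotient map is injective on that subset, the groups $H_j/N_j$ embed in $\bar G$, the group $\bar G$ is hyperbolic relative to them, and its cusped space $\bar X$ is $\delta$-hyperbolic. Up to loops and multiple edges, $\bar X$ is the quotient of $X$ by the kernel. So we may also require that $X\to\bar X$ be isometric on any given ball about $1$.

A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic \cite[Corollary 2.41]{Os1}. A finite subgroup of $\bar G$ has an orbit in $\bar X$ of diameter at most $C_0=C_0(\delta)$. If this orbit has depth greater than $C_0$, it lies in one horoball. The subgroup is then conjugate into some $H_j/N_j$, so it is trivial. Otherwise a conjugate of the subgroup lies in the ball of radius $3C_0$. If $X\to\bar X$ is injective on the ball of radius $6C_0$, this conjugate lifts to a finite subgroup of $G$, and is again trivial.

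For the norm estimate we use relative boundary amenability, as in \cite{Oz}. Let $\Sigma$ be the union of the supports of the measures in $\mathcal F$. Let $\Prob(Z)$ be the space of all probability measures on $Z$, with the $\ell^1$ metric. We claim that there is a continuous map $M\colon X\cup\partial X\to\Prob(Z)$ such that
\begin{equation}\label{eq:amen}
\sum_{s\in\Sigma}\|sM(\xi)-M(s\xi)\|_1<\eta^2\qquad(\xi\in\partial X).
\end{equation}

The parabolic points of $\partial X$ form a copy of the $G$-set $Z$, and we send each of them to its Dirac mass. There is a continuous equivariant surjection $\partial G\to\partial X$ that is one-to-one over all other points \cite{Tr}. By \cite{Ad}, there are asymptotically equivariant continuous maps $\partial G\to\Prob(G)$, which we push forward to $G/H_1$. Together these give Borel maps on $\partial X$ for which the left side of \eqref{eq:amen} tends to zero pointwise.

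By approximation in measure, the integral of that left side against any Borel probability measure on $\partial X$ can be made arbitrarily small with $M$ continuous. The left side is convex in $M$, so the Hahn--Banach theorem gives \eqref{eq:amen}.

Write $(\cdot|\cdot)$ for the Gromov product at $1$. By compactness, there is $R$ such that
\begin{equation}\label{eq:near}
\|sM(x)-M(y)\|_1<\eta^2\quad\text{if }s\in\Sigma,\ x,y\in X\text{ and }(sx|y)\ge R.
\end{equation}
Put $\ell=\max_{s\in\Sigma}d_X(1,s)$, and take $\delta$ to be a constant for the four-point condition. Fix an integer $R'\ge R+\ell+\delta$, and require $X\to\bar X$ to be isometric on the ball of radius $R'+\ell$.

Let $o\in\bar X$ be a vertex of depth $R'$. For $g\in\bar G$, take the vertex at distance $R'$ from $1$ on a geodesic $[1,go]$, and let $b(g)$ be its lift to the ball in $X$. For $s\in\Sigma$, the images of both $s\,b(g)$ and $b(\bar sg)$ have Gromov product at least $R'-\ell$ with $\bar sgo$. Hence $(s\,b(g)\,|\,b(\bar sg))\ge R$, and \eqref{eq:near} applies to this pair.

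Define an isometry $V\colon\ell^2(\bar G)\to\ell^2(\bar G\times Z)$ by $V\delta_g=\delta_g\otimes\sqrt{M(b(g))}$. The inequality $\|\sqrt p-\sqrt q\|_2^2\le\|p-q\|_1$ gives $\|sV-Vs\|\le\eta$ for $s\in\Sigma$. Therefore
\[
\|\bar f\|\le\|f\|_{\bar G\times Z}+\eta\le\|f\|_Z+\eta .
\]
The last inequality holds because $f\ge0$, by taking $\ell^2$ norms along the fibres of $\bar G\times Z\to Z$.
\end{proof}

\subsection{The relations}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Fix $\Gamma$ and $\{H_j\}$ as in Lemma \ref{lem:mal}. The family is non-empty because $\Gamma$ has more edges than vertices. Each $H_j$ is proper because $\|\mu\|_{G/H_j}<1$. Let $W_0$ be given by Lemma \ref{lem:fill}.

Take a random lift of $\Gamma$ with $\theta=k^{-413}$ and with fibres of size $n'=k^{100m}$, where $m$ is a new large parameter. Each lifted centre keeps the label of its image. Since $\theta|E(\Gamma)|\ge k^7n/2\ge k^5|V(\Gamma)|$, Lemma \ref{lem:lift}(2) applies.

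By Lemma \ref{lem:lift}(1), the expected number of cycles with $l\le10m$ centres is at most $2|V(\Gamma)|(kD\theta)^l=2|V(\Gamma)|k^{8l}$. So with probability tending to $1$, deleting $o(n')$ centres leaves a graph $\Gamma'$ of girth greater than $20m$.

We claim that, with probability tending to $1$, no two distinct reduced paths of length $2m$ in $\Gamma'$, starting at sites, have the same image in $\Gamma$. By the girth bound, two such paths meet in a single subpath or not at all. Their union is thus a forest with at most two components, and it has one of $O(m^3)$ shapes.

Fix a shape with $m+j$ centres. Each of the $m-j$ shared centres is visited at different times by the two paths, because $\Gamma'\to\Gamma$ is locally injective. So at least $(m-j)/2$ centres of the image path are determined by earlier ones, and there are at most $|V(\Gamma)|k^mD^{(m+j)/2}$ possible images. By Lemma \ref{lem:lift}(1), the expected number of pairs of this shape is at most
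\[
2|V(\Gamma)|\,k^m(n')^2\bigl(\theta\sqrt D\bigr)^{m+j}\le2|V(\Gamma)|\,k^{201m}k^{-203m}.
\]
This proves the claim. Fix a lift having all the above properties.

Now regard each edge of $\Gamma'$ as labelled by its image in $\Gamma$. This labelling is reduced, and every piece has length at most $2m$, which is less than one sixth of the girth. Apply Gromov's graphical small cancellation theorem \cite[Theorem 1]{Ol2} to the core of $\Gamma'$. It shows that the group generated by the edges of $\Gamma$, with the cycles of $\Gamma'$ as relators, is torsion-free and hyperbolic, and has no non-trivial reduced relation of length at most $20m$.

This group is the free product of a free group and the groups $H_j/N_j$, where $N_j$ is normally generated in $H_j$ by the cycles of $\Gamma'$ lying over the corresponding component. So each $H_j/N_j$ is torsion-free and hyperbolic, and $N_j$ avoids $W_0$ if $m$ is large. Let $\bar G$ be the quotient in Lemma \ref{lem:fill}. That lemma and Lemma \ref{lem:mal}(3) give conclusions (1) and (2).

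It remains to prove (3). Every closed path in $\Gamma'$ has trivial label in $\bar G$. Hence there is a map $y$ from the vertices of $\Gamma'$ to $\bar G$ such that $y(e(j))=y(e)\bar a_{e,j}$. Let $\sigma$ be the law of $(y(e),\bar\ba_e)$ for a uniformly chosen centre $e$. Let $\beta_j$ be the image under $y$ of the uniform measure on the sites of type $j$.

A colouring $\chi$ of $\bar G$ induces the colouring $\chi'=\chi\circ y$ of the sites of $\Gamma'$. Colour the sites $v$ of $\Gamma$ independently at random, using the law $\chi'_v$ at $v$, and call this colouring $\zeta$. By Lemma \ref{lem:lift}(2),
\[
\|P_{\Gamma',\chi'}-\E P_{\Gamma,\zeta}\|_1\le\frac1{10k}+o(1),
\]
uniformly in $\chi$. The distributions $\zeta_1,\dots,\zeta_k$ are independent, with $\E\zeta_j=\chi_*\beta_j$. Averaging Lemma \ref{lem:mal}(1) over $\zeta$ therefore gives
\[
\|\E P_{\Gamma,\zeta}-\mu^k\times\chi_*\beta_1\times\dots\times\chi_*\beta_k\|_1\le\frac1{5k}.
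\]
For large $m$, adding these estimates and projecting the labels to $\bar G$ proves \eqref{eq:dec} for $\bar\mu$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology 33 (1994).
\bibitem{AGM} I. Agol, D. Groves and J. F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem{AD} G. Arzhantseva and T. Delzant, \emph{Examples of random groups}, preprint, 2008.
\bibitem{BEG} M. Bj\"orklund, M. Einsiedler and A. Gorodnik, \emph{Quantitative multiple mixing}, J. Eur. Math. Soc. 22 (2020).
\bibitem{Bo} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BFH} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
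\bibitem{CT} P.-E. Caprace and A. Thom, \emph{On the Howe--Moore property for automorphism groups of buildings}, arXiv:2606.27993.
\bibitem{Ch} M. Chiodo, \emph{On torsion in finitely presented groups}, Groups Complex. Cryptol. 6 (2014).
\bibitem{CCLTV} R. Cluckers, Y. Cornulier, N. Louvet, R. Tessera and A. Valette, \emph{The Howe--Moore property for real and $p$-adic groups}, Math. Scand. 109 (2011).
\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem{Co} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in Lecture Notes in Math. 739, Springer, 1979.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{FS} D. Fisher and L. Silberman, \emph{Groups not acting on manifolds}, Int. Math. Res. Not. (2008).
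\bibitem{GGMT} M. Gerasimova, D. Gruber, N. Monod and A. Thom, \emph{Asymptotics of Cheeger constants and unitarisability of groups}, J. Funct. Anal. 278 (2020).
\bibitem{Gr} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).
\bibitem{GM} D. Groves and J. F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).
\bibitem{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).
\bibitem{KM} M. G. Karpovsky and V. D. Milman, \emph{Coordinate density of sets of vectors}, Discrete Math. 24 (1978).
\bibitem{KL} D. Kerr and H. Li, \emph{Independence in topological and $C^*$-dynamics}, Math. Ann. 338 (2007).
\bibitem{Mi} C. F. Miller III, \emph{Decision problems for groups: survey and reflections}, in MSRI Publ. 23, Springer, 1992.
\bibitem{Ne} A. Nevo, \emph{Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).
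\bibitem{Ol1} Y. Ollivier, \emph{Cogrowth and spectral gap of generic groups}, Ann. Inst. Fourier 55 (2005).
\bibitem{Ol2} Y. Ollivier, \emph{On a small cancellation theorem of Gromov}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006).
\bibitem{Os1} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Os2} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem{OS} D. Osin and D. Sonkin, \emph{Uniform Kazhdan groups}, preprint, 2006.
\bibitem{Oz} N. Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. 153 (2006).
\bibitem{Pa} P. Papasoglu, \emph{An algorithm detecting hyperbolic groups}, in DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25, Amer. Math. Soc., 1996.
\bibitem{Si} L. Silberman, \emph{Addendum to ``Random walk in random groups'' by M. Gromov}, Geom. Funct. Anal. 13 (2003).
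\bibitem{Tr} H. C. Tran, \emph{Relations between various boundaries of relatively hyperbolic groups}, Internat. J. Algebra Comput. 23 (2013).
\bibitem{Wo} W. Woess, \emph{Random walks on infinite graphs and groups}, Cambridge Univ. Press, 2000.
\end{thebibliography}

\end{document}
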